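\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{{\tt OPT}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\gain}{\operatorname{gain}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Truthful Mechanisms from Approximation Algorithms\\ via Exponential Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a prior-free black-box reduction from dominant strategy mechanism design to algorithm design. There are $n$ buyers, each with arbitrary private values in $[0,1]$ for a constant number of possible allocations. The feasibility constraint is downward closed, and otherwise arbitrary and unknown. From any $\alpha$-approximation algorithm for welfare we construct a mechanism that is exactly truthful in expectation and ex-post individually rational. Its expected welfare is at least $\alpha\cdot\OPT-\eps n$ on every input, and it runs in polynomial time for each fixed $\eps$. No maximal-in-distributional-range reduction has this guarantee. For independent priors, the same construction preserves the expected welfare of an arbitrary algorithm up to $\eps n$. For single-parameter buyers it also earns an $\alpha$ fraction of the optimal Bayesian revenue, up to $\eps n$, in dominant strategies.
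\end{abstract}

\section{Introduction}
This paper gives a general method for making an approximation algorithm truthful. Such methods are known when the goal is Bayesian incentive compatibility (BIC). Cai, Daskalakis and Weinberg~\cite{CDW13} and Bhalgat, Gollapudi and Munagala~\cite{BGM} turn an approximation algorithm for welfare over a downward-closed constraint into an auction with the same approximation ratio for revenue. The reductions of~\cite{HL10,HKM11,BH11,DHKN17} preserve the expected welfare of any algorithm.

In all of these mechanisms, a buyer's reason to bid truthfully rests on his believing the designer's prior. Bhalgat et al.\ single out this dependence as a weakness. They remove it from the participation constraint, but it remains in the incentive constraint. Removing it altogether leads to a basic question of algorithmic mechanism design: {\em Can an arbitrary approximation algorithm be made truthful in dominant strategies, with no prior and with the same guarantee?}

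For unrestricted feasibility constraints the answer is no~\cite{CIL12,PS14}. Those lower bounds rely on constraints that forbid turning a buyer away. The downward-closed case, which includes knapsack and combinatorial auctions, was left open even for single-parameter buyers~\cite{Suk17}. So was the variant that asks to preserve expected welfare under a prior~\cite{CIL12}. Gergatsouli, Lucier and Tzamos~\cite{GLT19} conjectured that this variant is impossible.

\paragraph{\bf Our Contributions}
We answer both questions positively when the loss is measured per buyer, and we do so for multi-parameter buyers. The reduction treats the algorithm as a black box and does not know the feasibility constraint. The resulting mechanism is exactly truthful in expectation at every bid vector.

The loss is additive. If the optimum is $\Omega(n)$ and $\alpha$ is a constant, it amounts to a factor $1-\eps$, so truthful mechanisms attain the same approximation ratios as algorithms. This is the case, for example, whenever values lie in a bounded positive range and a constant fraction of the buyers can be served together. We obtain no multiplicative guarantee when the optimum is $o(n)$. Also, unlike in the BIC reductions above, $1/\eps$ appears in the exponent of the running time, and that exponent is very large.

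\paragraph{\bf Informal Problem Statements and Our Results}
Each buyer receives one of $d=O(1)$ options or nothing. His options may be numbers of units, service levels, or bundles of a few items, and they may differ from buyer to buyer. His values for them are arbitrary numbers in $[0,1]$.
\begin{itemize}
\item {\em Worst-case welfare} (Theorem~\ref{thm:main}): An $\alpha$-approximation algorithm yields a truthful mechanism with welfare $\alpha\cdot\OPT-\eps n$ on every input.
\item {\em Expected welfare} (Theorem~\ref{thm:bayes}): For independent buyers, any algorithm yields a truthful mechanism with the same expected welfare, up to $\eps n$.
\item {\em Revenue} (Theorem~\ref{thm:revenue}): For independent single-parameter buyers, an $\alpha$-approximation for welfare yields a truthful auction with an $\alpha$ fraction of the optimal BIC revenue, up to $\eps n$.
\item {\em General constraints} (Theorem~\ref{thm:general}): Without downward closure the worst-case welfare guarantee still holds, and at every type vector the average buyer gains at most $\eps$ by lying.
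\end{itemize}

\paragraph{\bf Overview of the Technique}
If an allocation rule is not truthful for a buyer, then shifting his types along some cycle increases his welfare~\cite{Rochet}. Bayesian reductions perform such shifts in a way that preserves the prior, so the other buyers are unaffected. We have no prior, so we create one by adding noise to the bids. However, the procedure that performs the shifts must not know the center of the noise, since the center is the bid vector. Its moves therefore change the input distribution. The algorithm can detect the change and respond with bad outcomes.

Our main tool is a random walk that performs the shifts without suffering this loss (Section~\ref{sec:walk}). It weights each input by the exponential of a smoothed score. An entropy argument shows that the score hardly drops, and the smoothing prevents the walk from getting stuck. The walk need not mix.

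It follows that a rule which is far from truthful can be improved by a local search that uses the rule as an oracle (Section~\ref{sec:iron}). Welfare is bounded, so a constant number of nested searches leaves little to improve. We then offer each buyer a menu that does not depend on his bid, and use downward closure to deliver exactly the entry he prefers (Section~\ref{sec:mech}).

\paragraph{\bf Related Work}
Prior-free reductions with essentially no loss are known for algorithms that certify an integrality gap~\cite{LS05}, for packing problems with an FPTAS~\cite{DR10}, and for symmetric single-parameter problems~\cite{HWZ11}. For general downward-closed single-parameter problems, the reduction of Babaioff, Lavi and Pavlov~\cite{BLP09} loses a factor logarithmic in the range of values. Suksompong~\cite{Suk17} obtains a constant factor for a constant number of widely separated values. He also shows that the algorithm's welfare cannot in general be preserved input by input. We know of no earlier reduction that keeps the ratio up to $\eps n$, even for $d=1$.

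Gergatsouli et al.~\cite{GLT19} rule out reductions that are maximal in distributional range (MIDR), which is the standard route to truthfulness for multi-parameter buyers. Their instances have welfare $o(n)$. Appendix~\ref{sec:midr} adapts their construction to show that MIDR reductions fail in our regime too.

Several ingredients are borrowed. Improving welfare by rematching a buyer's types is the idea behind~\cite{HL10,HKM11,BH11}. Discarding allocations at random to meet exact probabilities is standard; see~\cite{BGM}. Using the decrease of relative entropy to analyze a chain that has not mixed follows the locally stationary distributions of Liu et al.~\cite{LMRRW24}.

\section{Preliminaries}
An outcome is a vector $x=(x_1,\dots,x_n)$ with $x_i\in\{0,e_1,\dots,e_d\}\subset\R^d$. The set $\F$ of feasible outcomes is {\em downward closed}: replacing any $x_i$ by $0$ preserves feasibility. Buyer $i$ has a type $t_i\in[0,1]^d$, and his utility is $t_i\cdot x_i$ minus his payment. Let $\OPT(t)=\max_{x\in\F}t\cdot x$. We store lotteries over $\F$ explicitly, and use the same symbol for a lottery and its mean.

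Throughout, $d$ is fixed and $O(\cdot)$ hides constants that depend only on $d$. We may assume that $\eps$ is below a constant depending on $d$.

\subsection{Dominant Strategy Incentive Compatibility}
A mechanism is {\em DSIC}, or truthful in expectation, if for all bids of the others, bidding truthfully maximizes a buyer's expected utility over the mechanism's coins. It is {\em ex-post IR} if a truthful buyer has non-negative utility in every realization.

For $B\subset\R^d$ and $g:B\to\R^d$, the {\em defect} $\df_B(g)$ is the infimum of the numbers $\delta$ for which some prices $p:B\to\R$ satisfy
\begin{equation}\label{eq:def}
a\cdot\big(g(a')-g(a)\big)-p(a')+p(a)\le\delta\qquad\forall a,a'\in B.
\end{equation}
The defect is non-negative, convex and positively homogeneous in $g$, and adding a constant vector to $g$ does not change it. If $B\subseteq[-M,M]^d$, then changing $g$ by at most $e$ everywhere changes the defect by $O(Me)$. Summing~\eqref{eq:def} shows that the mean of $a\cdot(g(a')-g(a))$ over the edges $(a,a')$ of a directed cycle is at most the defect.

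For finite $B$, a linear program finds optimal prices. For these prices~\eqref{eq:def} is tight on every edge of some simple cycle, possibly a loop. Otherwise the tight edges would be acyclic, and perturbing the prices along a topological order would lower $\delta$.

\subsection{Problem Statement}
We have oracle access to an algorithm $\A:[0,1]^{nd}\to\F$. It is an {\em $\alpha$-approximation} if $\E[t\cdot\A(t)]\ge\alpha\cdot\OPT(t)$ for all $t$. If $\A$ is randomized, we draw its coins once and reuse them in all calls.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a mechanism that accesses $\F$ only through $\A$ and runs in time $(2n)^{{\rm poly}(1/\eps)}$. For every $\A$ it is feasible, DSIC and ex-post IR, and its payments are non-negative. If $\A$ is an $\alpha$-approximation, then at every $t\in[0,1]^{nd}$ its expected welfare is at least $\alpha\cdot\OPT(t)-\eps n$.
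\end{theorem}
We prove all bounds with loss $O(\eps n)$, which suffices after rescaling $\eps$.

\section{The Exponential Weights Walk}\label{sec:walk}
This section does not involve mechanisms. Let $C$ be a set of size $q$, and let $G:C^m\to[-D,0]$ be an arbitrary score function. Each coordinate $i$ comes with a simple directed cycle $Z_i$ in $C$, possibly a loop. Starting from a random point of unknown distribution, we want to advance many coordinates along their cycles while keeping the score high.

Fix $\beta>0$, $\lambda\le1/(8q)$ and $s=\lambda^2$. To {\em jitter} a point of $C^m$, pick $\sigma$ uniformly from $[s,2s]$, and then redraw each coordinate uniformly from $C$, independently with probability $1-e^{-\sigma}$. Let $V(w)$ be the expected value of $G$ at a jitter of $w$, and let
\[\pi(w)\propto e^{\beta V(w)}.\]
We write $\pi_i$ for the distribution of coordinate $i$ under $\pi$, given the current values of the other coordinates.

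\begin{center}
\fbox{\begin{minipage}{5.7in}
{\sc Walk}$(v)$: Set $w=v$. Repeat $m$ times: pick a coordinate $i$ uniformly, and do one of the following.
\begin{itemize}
\item With probability $s$, redraw $w_i$ from $\pi_i$.
\item With probability $\lambda$, {\em attempt a rotation}: if $w_i$ lies on $Z_i$, move it to its successor with probability $\min_j\pi_i(j)/\pi_i(w_i)$.
\item Otherwise do nothing.
\end{itemize}
Return a jitter of $w$.
\end{minipage}}
\end{center}

Call a coordinate {\em irregular} if it is redrawn, in the loop or in the final jitter, or if it has two or more rotation attempts. Every other coordinate is either unchanged or {\em advanced}, meaning that it has moved exactly one step along its cycle.

\begin{lemma}\label{lem:walk}
Let $v\in C^m$ be random with entropy $m\ln q-\Delta$. Let $v'$ be a jitter of $v$, and let $w$ be the output of {\sc Walk}$(v)$. Then:
\begin{enumerate}
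\item[(a)] $\E G(w)\ge\E G(v')-\Delta/\beta$.
\item[(b)] Each coordinate is irregular with probability at most $4s$.
\item[(c)] Coordinate $i$ is advanced with probability at least $\lambda/(16q^2)-\lambda h_i$, where $h_i\ge0$ and $\sum_ih_i\le4q^2(\Delta+\beta D)/s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w^l$ be the state after $l$ steps, and let $\mu^l_i$ be the law of $w^l_i$ given $w^l_{-i}$. Put $\Phi_l=H(w^l)+\beta\,\E V(w^l)$. This is a constant minus the relative entropy of $w^l$ with respect to $\pi$.

A rotation attempt preserves $\pi$, since it sends the same mass along every edge of $Z_i$. So it does not increase the relative entropy. By the chain rule, redrawing coordinate $i$ decreases the relative entropy by $\E\KL(\mu_i^l\|\pi_i)$. Convexity of relative entropy gives
\begin{equation}\label{eq:diss}
\Phi_{l+1}-\Phi_l\ge\frac sm\sum_i\E\KL(\mu^l_i\|\pi_i)\ge0.
\end{equation}
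Since $H(w^m)\le H(v)+\Delta$, we get $\E V(w^m)\ge\E V(v)-\Delta/\beta$, which is (a). We also get $\Phi_m-\Phi_0\le\Delta+\beta D$. For (b), the probability is at most $s+2s+\lambda^2/2$.

For (c), let $L=\sum_i(E_i-{\rm Id})$, where $E_i$ averages a function uniformly over coordinate $i$. Then $V=\frac1s\int_s^{2s}e^{\sigma L}G\,d\sigma$. Hence at every point
\begin{equation}\label{eq:lap}
LV=\frac{e^{2sL}G-e^{sL}G}{s}\ge-\frac Ds.
\end{equation}
Let $\nu$ be the uniform distribution on $C$. Expanding the definitions, with $w^l_{-i}$ fixed, gives
\[\KL(\nu\|\pi_i)=\KL(\mu_i^l\|\pi_i)-\KL(\mu_i^l\|\nu)+\beta\big(\E_{\mu_i^l}V-\E_\nu V\big).\]
After we take expectations and sum over $i$, the last term becomes $-\beta\,\E\,LV(w^l)$. So~\eqref{eq:diss} and~\eqref{eq:lap} imply
\[\frac1m\sum_{l=0}^{m-1}\sum_i\E\KL(\nu\|\pi_i)\le\frac{\Delta+2\beta D}{s}.\]
Call $i$ {\em stiff} at a step if $\min_j\pi_i(j)<1/(2q)$. Pinsker's inequality then gives $\KL(\nu\|\pi_i)\ge1/(2q^2)$. If $\rho_i$ is the probability that $i$ is stiff at a uniformly random step, we obtain $\sum_i\rho_i\le2q^2(\Delta+2\beta D)/s$.

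Let $\Delta_i=\ln q-H(v_i)$, so that $\sum_i\Delta_i\le\Delta$. By Pinsker's inequality, $v_i$ lies on $Z_i$ with probability at least $1/q-\sqrt{\Delta_i/2}\ge1/(2q)-q\Delta_i$.

Say that a coordinate is touched when it is redrawn or has a rotation attempt. Fix a step. Coordinate $i$ is touched earlier with probability at most $2\lambda$. It has a rotation attempt at this step with probability $\lambda/m$, independently of the past. If it is on $Z_i$ and not stiff, the attempt succeeds with probability at least $1/(2q)$. Independently of all this, it is untouched afterwards with probability at least $1/2$. Summing over the steps, $i$ is advanced with probability at least
\[\frac{\lambda}{4q}\Big(\frac1{2q}-q\Delta_i-\rho_i-2\lambda\Big)\ge\frac{\lambda}{16q^2}-\lambda(\Delta_i+\rho_i).\]
Take $h_i=\Delta_i+\rho_i$.
\end{proof}

\section{Ironing Without a Prior}\label{sec:iron}
A {\em rule} is a map from $\Z^{nd}$ to lotteries over $\F$. Its input is a bid vector scaled by a large integer $K$. Starting from any rule $x^0$, we build a rule with almost the same welfare and with small defect on small cells of the grid.

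\paragraph{\bf Parameters}
Let $M$ be an integer polynomial in $1/\eps$, to be fixed in Section~\ref{sec:mech}. Let $C=\{0,\dots,M\}^d$ and $q=|C|$. We write $a\lesssim b$ for $a\le(M/\eps)^{O(1)}b$; the hidden factor depends on neither $K$ nor $n$. Let $K$ be a twentieth power that is a sufficiently large polynomial in $M/\eps$. Set
\[\lambda=K^{-1/20},\qquad s=\lambda^2,\qquad\beta=K^{-1/2},\qquad\zeta=K^{-2},\qquad\tau=\zeta^4,\]
\[T=\frac{K^2}{\tau s},\qquad R=\Big\lfloor\frac{\eps^2K^2}{2\tau sM^2}\Big\rfloor,\qquad u=\frac{\tau sn}{K}.\]
All error terms will be compared with $u=\tau nK^{-11/10}$. We assume $n\ge K^{20}$, and treat smaller $n$ in Section~\ref{sec:finish}.

\subsection{The Noise}
A {\em random cell} for buyer $i$ at $v\in\Z^{nd}$ is the set $c_i+C$, where $v_i-c_i$ is uniform in $C$. A {\em sparse jitter} of $v$ puts each buyer into a block $I$ independently with probability $\tau$. It then picks a random cell for each $i\in I$ and jitters $v_I$ within the product of these cells. The displacement is independent of $v$. Given $\sigma$, the displacements of the buyers are i.i.d.\ and symmetric, and each is non-zero with probability at most $2\tau s$.

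Let $\bar t=\lfloor Kt\rfloor/K$. The {\em noisy bid vector} is
\begin{equation}\label{eq:noise}
v=K\bar t+\lfloor Kz\rfloor+\xi.
\end{equation}
Here $\xi$ is the sum of the displacements of $r$ independent sparse jitters, with $r$ uniform in $\{0,\dots,R-1\}$. The coordinates of $z$ are i.i.d.\ with density $\phi(y)\propto(\eps^2+y^2)^{-2}$. This density has variance $\eps^2$ and satisfies
\begin{equation}\label{eq:dens}
|\phi'|\le\frac2\eps\,\phi,\qquad|\phi''|\le\frac8{\eps^2}\,\phi,\qquad\phi(y+h)\le\frac{400}{\eps^4}\,\phi(y)\quad\mbox{for }|h|\le3.
\end{equation}
Put $\Lambda=(400/\eps^4)^d$. Each coordinate of $\xi$ has variance at most $2\tau sM^2R\le\eps^2K^2$, so
\begin{equation}\label{eq:close}
\E\|v-Kt\|_1=O(\eps Kn).
\end{equation}
Given $\xi$, the vectors $v_i$ are independent. By the first bound in~\eqref{eq:dens}, their laws are nearly flat:
\begin{equation}\label{eq:flat}
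\Big|\frac{\Pr[v_i=a+h\mid\xi]}{\Pr[v_i=a\mid\xi]}-1\Big|\lesssim\frac1K\qquad\mbox{whenever }\|h\|_\infty\le M.
\end{equation}

\subsection{The Improvement Step}
Define the regularized welfare of a lottery $y$ at $v$ by
\[U(v,y)=v\cdot y-\eps K\|y\|_2^2.\]
Given a rule $x$, the improved rule $x^+$ acts as follows on input $v$.
\begin{enumerate}
\item Draw a sparse jitter $v'$ of $v$, with block $I$ and cells $c_i+C$. Put $c_i=v_i$ for $i\notin I$. Below, $w$ ranges over the points that agree with $v$ outside $I$ and have $\hat w_i:=w_i-c_i\in C$ for $i\in I$. We identify this set of points with $C^{|I|}$.
\item Draw $\omega$ uniformly from $[0,1)$. For $i\in I$ and $j\in C$, let $\tilde x_i(j)$ be $x_i(c_i+j,v_{-i})$ with each coordinate $y$ rounded to $\zeta\lfloor y/\zeta+\omega\rfloor$.
\item For $i\in I$, compute $D_i=\df_C(\tilde x_i)$, optimal prices $p_i$ with minimum $0$, and a tight cycle $Z_i$. Thus
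\[\gamma_i(j,j'):=j\cdot\big(\tilde x_i(j')-\tilde x_i(j)\big)-p_i(j')+p_i(j)\le D_i,\]
with equality on the edges of $Z_i$. Let $D=\sum_{i\in I}D_i$.
\item Define
\[S(w)=U(c,x(w))+\sum_{i\in I}p_i(\hat w_i),\qquad\err(w)=M\sum_{i\in I}\|x_i(w)-\tilde x_i(\hat w_i)\|_1,\]
\[b=\lceil S(v)\rceil,\qquad G(w)=-\min\big\{D,\ (b-S(w)+\err(w))^+\big\}.\]
\item Run {\sc Walk}$(v)$ with score $G$ and cycles $Z_i$, and call its output $w^*$. Return the lottery that maximizes $U(v,\cdot)$ among
\[x(v),\qquad x(v'),\qquad\tfrac12\big(x(v)+x(v')\big),\qquad x(w^*).\]
\end{enumerate}
Note that $D_i$, $p_i$ and $|\gamma_i|$ are all $\lesssim1$. The coins of the step are drawn once and used for every input, so $x^+$ is again a rule.

Let $x^{\ell+1}=(x^\ell)^+$, with fresh coins at each level. The {\em ironed rule} is $x=x^\ell$, where $\ell$ is uniform in $\{0,\dots,T-1\}$.

\begin{theorem}\label{thm:iron}
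Fix $x^0$ and $t\in[0,1]^{nd}$. Let $x$ be the ironed rule, and let $v$ be drawn independently from~\eqref{eq:noise}. Let $\delta_i$ be the defect on $C$ of $j\mapsto x_i(c_i+j,v_{-i})$, where $c_i+C$ is a random cell at $v$. Then
\[\E[t\cdot x(v)]\ge\E[t\cdot x^0(v)]-O(\eps n)\qquad\mbox{and}\qquad\E\sum_{i=1}^n\delta_i\lesssim\frac{\lambda n}K.\]
\end{theorem}

The first claim is immediate. We have $U(v,x(v))\ge U(v,x^0(v))$ for all $v$, the regularizer is at most $\eps Kn$, and~\eqref{eq:close} holds. The next subsection proves the second claim.

\subsection{Analysis}
Consider one more improvement step, applied to the ironed rule $x$ at the noisy vector $v$. Write $f(v)=U(v,x(v))$ and $\gain=U(v,x^+(v))-f(v)\ge0$. We first show that the gain is small, and then that a large defect would make it large.

\begin{lemma}\label{lem:stable}
We have $\E[\gain]\lesssim u$, \ $\E\big(f(v)-U(v,x(v'))\big)^+\lesssim u$, \ and $\E\|x(v)-x(v')\|_1\lesssim\zeta^2n$.
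\end{lemma}
\begin{proof}
For any rule and any number $r\le R$ of jitters, $\E|f(v)|=O(Kn)$. Telescoping over $\ell$ gives $\E[\gain]=O(Kn/T)\lesssim u$. Telescoping over $r$ gives $\E[f(v)-f(v')]=O(Kn/R)\lesssim u$.

Next, $f(v')-U(v,x(v'))=\sum_ih_i\cdot x_i(v')$, where $h=v'-v$. Given $\sigma$ and $h_{-i}$, the displacement $h_i$ has mean zero. So the $i$th term has the same expectation as
\[h_i\cdot\big(x_i(v_i+h_i,v'_{-i})-x_i(v_i,v'_{-i})\big).\]
Averaging over $v_i$ and using~\eqref{eq:flat}, this expectation is $\lesssim\tau s/K$. Hence $\E[f(v)-U(v,x(v'))]\lesssim u$. The negative part of $f(v)-U(v,x(v'))$ is at most the gain, so the second bound follows.

Finally, the midpoint candidate in step 5 shows that
\[\frac{\eps K}4\|x(v)-x(v')\|_2^2\le\gain+\frac12\big(f(v)-U(v,x(v'))\big).\]
Thus $\E\|x(v)-x(v')\|_2^2\lesssim u\le\zeta^4n$. Cauchy--Schwarz gives the third bound.
\end{proof}

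The score $G$ depends on $v$, so we must check that knowing it reveals little about $v$. Let $\mathcal B$ consist of $x,\xi,I,c$ and $\omega$. Let $\Sigma=(\mathcal B,\tilde x,b)$. Then $\Sigma$ determines $G$, the cycles $Z_i$ and the functions $\gamma_i$. For each value of $\Sigma$, let $\Delta$ be $|I|\ln q$ minus the entropy of $v_I$ given that value.

\begin{lemma}\label{lem:entropy}
We have $\E[\err(v)+\err(v')]\lesssim u$ and $\E\Delta\lesssim\tau nK^{-9/5}$.
\end{lemma}
\begin{proof}
Given $x$ and $\xi$, the pair $(v_{-i},v'_{-i})$ is independent of $v_i$, of the event $i\in I$, and of the cell of $i$. By~\eqref{eq:flat}, the law of $c_i+j$ given $i\in I$ is at most twice the law of $v_i$. Also $v_i'=v_i$ when $i\notin I$, which has probability at least $1/2$. Therefore
\begin{equation}\label{eq:profile}
\E\sum_{i\in I}\sum_{j\in C}\|x_i(c_i+j,v_{-i})-x_i(c_i+j,v'_{-i})\|_1\le4q\tau\,\E\|x(v)-x(v')\|_1\lesssim\tau n\zeta^2.
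\end{equation}
Rounding moves a coordinate by at most $\zeta$. So both errors have expectation $\lesssim\tau n\zeta\le u$.

Given $\mathcal B$, the $v_i$ with $i\in I$ are independent. By~\eqref{eq:flat}, and since relative entropy is at most the $\chi^2$ divergence, each has entropy within $\lesssim K^{-2}$ of $\ln q$. Hence
\[\E\Delta\lesssim\tau nK^{-2}+H(\tilde x\mid\mathcal B)+H(b\mid\mathcal B).\]
Given $\mathcal B$, the integer $b$ has $\lesssim\|c\|_1+Kn$ possible values. So $H(b\mid\mathcal B)\lesssim\ln(Kn)\lesssim\tau nK^{-2}$, using $n\ge K^{20}$.

It remains to bound $H(\tilde x\mid\mathcal B)$. Let $\tilde x'$ be the table of step 2 computed at $v'$, with the same cells and the same $\omega$. Two numbers $y,y'$ round differently with probability at most $|y-y'|/\zeta$. By~\eqref{eq:profile}, the tables $\tilde x$ and $\tilde x'$ differ in $\lesssim\tau n\zeta$ entries in expectation. Predict each entry of $\tilde x$ by giving probability $1-\zeta$ to its value in $\tilde x'$, and $\zeta^2$ to each of the other $1/\zeta$ values. Entropy is at most cross-entropy, so
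\[H(\tilde x\mid v',\mathcal B)\lesssim\tau n\zeta\ln K.\]

Let $I_0\subseteq I$ be the buyers that the jitter does not redraw. Each buyer of $I$ is in $I_0$ with probability at most $1-s/2$. Fix $\mathcal B$ and $I_0$. Since the $v_i$ are independent, the chain rule for mutual information gives
\[{\rm I}(\tilde x;v_{I_0})\le\sum_{i\in I_0}{\rm I}(\tilde x;v_i\mid v_{<i}).\]
The same sum over all of $I$ equals the entropy of $\tilde x$. The point $v'$ depends on $v_I$ only through $I_0$ and $v_{I_0}$. Averaging over $I_0$ and $\mathcal B$, we get $H(\tilde x\mid v',\mathcal B)\ge\frac s2H(\tilde x\mid\mathcal B)$. Hence $H(\tilde x\mid\mathcal B)\lesssim\tau n\zeta(\ln K)/s\lesssim\tau nK^{-9/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iron}]
Let $\Gamma(w)=\sum_{i\in I}\gamma_i(\hat v_i,\hat w_i)$, so that $\Gamma(w)\le D$. Since $U(v,y)=U(c,y)+\sum_{i\in I}\hat v_i\cdot y_i$, every $w$ satisfies
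\begin{equation}\label{eq:split}
\Big|\,U(v,x(w))-f(v)-\big(S(w)-S(v)+\Gamma(w)\big)\Big|\le\err(w)+\err(v).
\end{equation}
It follows that
\begin{equation}\label{eq:gain}
\gain\ge G(w^*)+\Gamma(w^*)-\err(v).
\end{equation}
Indeed, if $G(w^*)=-D$, the right side is not positive. Otherwise $G(w^*)\le S(w^*)-S(v)-\err(w^*)$, and~\eqref{eq:split} applies. We bound $G(w^*)$ and $\Gamma(w^*)$ by applying Lemma~\ref{lem:walk} for each value of $\Sigma$.

\smallskip\noindent{\em The score.} By~\eqref{eq:split},
\[-G(v')\le1+\big(f(v)-U(v,x(v'))\big)^++\Gamma(v')^++2\err(v')+\err(v).\]
The jitter moves each buyer of $I$ with probability at most $2s$, so $\E\,\Gamma(v')^+\le2s\,\E D$. Also $\E\Delta/\beta\lesssim u$. Lemmas~\ref{lem:walk}(a), \ref{lem:stable} and~\ref{lem:entropy} give
\begin{equation}\label{eq:score}
-\E G(w^*)\lesssim u+s\,\E D.
\end{equation}

\smallskip\noindent{\em The moves.} An unchanged buyer contributes $0$ to $\Gamma(w^*)$, and an advanced buyer contributes $D_i$. To handle irregular buyers, let $\bar\jmath$ be the center of $C$ and put $\kappa_i=\frac1q\sum_j(j-\bar\jmath)\cdot\tilde x_i(j)$. The numbers $D_i-\gamma_i(j,j')$ are non-negative and sum to $q^2(D_i+\kappa_i)$. So every $\gamma_i(j,j')$ is at least $-q^2(D_i+\kappa_i)$.

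By~\eqref{eq:flat}, the expectation of $x_i(c_i+j,v_{-i})$ given $i\in I$ varies with $j$ by $\lesssim1/K$. Since $\sum_j(j-\bar\jmath)=0$, we get $\E\sum_{i\in I}\kappa_i\lesssim\tau n/K$. Parts (b) and (c) of Lemma~\ref{lem:walk} now yield
\begin{equation}\label{eq:moves}
\frac{\lambda\,\E D}{16q^2}-\E\,\Gamma(w^*)\lesssim\frac\lambda s\big(\E\Delta+\beta\,\E D\big)+s\Big(\E D+\frac{\tau n}K\Big)\lesssim u+\Big(s+\frac{\lambda\beta}s\Big)\E D.
\end{equation}

\smallskip
Combining~\eqref{eq:gain}--\eqref{eq:moves} with $\E[\gain]\lesssim u$, we obtain
\[\lambda\,\E D\lesssim u+\lambda\big(K^{-1/20}+K^{-2/5}\big)\,\E D.\]
For large enough $K$, the last term is absorbed by the left side. So $\E D\lesssim u/\lambda=\tau\lambda n/K$. Each buyer is in $I$ with probability $\tau$, and then his $D_i$ is within $\lesssim\zeta$ of $\delta_i$. Dividing by $\tau$ proves the theorem.
\end{proof}

\subsection{Efficient Computation via Sampling}
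A step of {\sc Walk} needs $q$ values of $V$, and its transition probabilities are Lipschitz in these values. Each value is the mean of a random variable in $[-D,0]$, so it can be estimated by sampling. Since $n\ge K^{20}$, the improvement step can be simulated to total variation distance $n^{-2}$ with $n^{O(1)}$ random bits and $n^{O(1)}$ evaluations of $x$. This changes the expected gain by $O(K/n)\lesssim u$, so the analysis is unaffected. The comparison in step 5 is always made exactly.

One evaluation of the ironed rule therefore takes time $n^{O(T)}$, counting a call to $x^0$ as one step. It returns a mixture of at most $2^T$ outputs of $x^0$.

\section{The Overall Mechanism}\label{sec:mech}
Define thresholds $\theta_0=\eps^2/\Lambda$ and $\theta_{k+1}=\theta_k^6$. Let $\eta=\theta_{d+1}$ and $M=\lceil1/(\eps^2\eta)\rceil$. For fixed $d$, the numbers $M$, $K$ and $T$ are polynomial in $1/\eps$.

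The mechanism draws the ironed rule $x$ and the shift $\xi$ independently of the bids. For $y\in\R^{nd}$ and $a\in\R^d$, put
\[X(y)=\E_z\,x\big(\lfloor K(y+z)\rfloor+\xi\big),\qquad g_i(a)=X_i(a,\bar t_{-i}).\]
Let $B=[-1,2]^d$. By~\eqref{eq:dens}, the first derivatives of $g_i$ are $O(1/\eps)$ and its second derivatives are $O(1/\eps^2)$. Moreover, each coordinate of $g_i$ varies over $B$ by a factor of at most $\Lambda$.

\subsection{From Cells to the Whole Type Space}
\begin{lemma}\label{lem:global}
For every $t$, we have $\E\sum_i\df_B(g_i)=O(\eps\eta n)$.
\end{lemma}
\begin{proof}
Fix $x$, $\xi$, a buyer $i$ and a point $a\in B$. Let $\bar\delta_i=\E[\delta_i\mid x,\xi]$. The map $j\mapsto g_i(a+j/K)$ on $C$ is the average of the maps $j\mapsto x_i(c'+j,v_{-i})$, where $c'=\lfloor K(a+z_i)\rfloor+\xi_i$. By~\eqref{eq:dens}, the law of $c'$ is at most $\Lambda$ times the law of the corner $c_i$ of a random cell. By convexity, the map has defect at most $\Lambda\bar\delta_i$. If $J$ is the Jacobian of $g_i$ at $a$, Taylor's theorem gives
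\[\df_C(j\mapsto Jj)\le e:=K\Lambda\bar\delta_i+O\big(M^3/(\eps^2K)\big).\]

We test this bound on two kinds of cycle. A cycle of length two gives $h^\top Jh\ge-2e$ for every integer $h$ with $\|h\|_\infty\le M$. For a real $h$ with $\|h\|_\infty\le1$, rounding $Mh$ then gives $h^\top Jh\ge-O(e')$, where $e'=e+1/(\eps M)$.

Next, traverse the boundary of an $M\times M$ square in the plane of coordinates $o,o'$, in $4M$ unit steps. The sum of $j\cdot J(j'-j)$ over its edges is $\pm M^2(J_{oo'}-J_{o'o})+O(M/\eps)$, with the sign given by the orientation. This sum is at most $4Me$ for both orientations, so $|J_{oo'}-J_{o'o}|=O(e')$.

Both bounds hold throughout $B$. Let $\psi(a)=\int_0^1a\cdot g_i(ya)\,dy$. For $a,a'\in B$, Stokes' theorem on the triangle with vertices $0,a',a$ gives the first inequality below, and the bound on $h^\top Jh$ gives the second:
\[\psi(a)-\psi(a')\ge\int_0^1(a-a')\cdot g_i\big(a'+y(a-a')\big)\,dy-O(e')\ge(a-a')\cdot g_i(a')-O(e').\]
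So the prices $p(a)=a\cdot g_i(a)-\psi(a)$ show that $\df_B(g_i)=O(e')$.

Sum over $i$ and take expectations. The terms $1/(\eps M)$ contribute $O(\eps\eta n)$. By Theorem~\ref{thm:iron}, the terms $e$ contribute $\lesssim\lambda n$, which is at most $\eps\eta n$ for large enough $K$.
\end{proof}

\subsection{Exact Truthfulness}
The mechanism also draws $N=O(\eta^{-2}\log K)$ independent copies of $z$. Let $\hat X$ and $\hat g_i$ be $X$ and $g_i$ with the expectation replaced by the average over these copies. Then $\hat X(\bar t)$ is an explicit lottery over $\F$. Let $B_K$ be the set of points of $B$ whose coordinates are multiples of $1/K$. By Hoeffding's inequality, for each $i$ we have $\|\hat g_i-g_i\|_\infty\le\eta$ on $B_K$ with probability at least $1-\eps$.

For buyer $i$, compute optimal prices $p$ for $\df_{B_K}(\hat g_i)$, shifted to have minimum $0$. For a set $Q$ of options, consider the menu
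\[\Big\{\big((1-\eps)\,\hat g_i(a)|_Q,\ (1-\eps)\,p(a)\big):a\in B_K\Big\},\]
where $|_Q$ sets the coordinates outside $Q$ to zero. Call the menu {\em safe} if the following holds for every $a\in B_K\cap[0,1]^d$: whenever an entry is within $1/K$ of the best utility for type $a$, its allocation $y$ satisfies
\begin{equation}\label{eq:safe}
\hat g_{io}(a)-2\eps\le y_o\le\hat g_{io}(a)\qquad\mbox{for every option }o.
\end{equation}
Safety is a finite check. Neither the menus nor their safety depend on $t_i$.

\begin{lemma}\label{lem:safe}
If $\df_B(g_i)\le\eta$ and $\|\hat g_i-g_i\|_\infty\le\eta$ on $B_K$, then some $Q$ gives a safe menu.
\end{lemma}
\begin{proof}
We drop the index $i$. Let $m_o=\max_Bg_o$. One of the $d+1$ intervals $(\theta_{k+1},\theta_k]$, $0\le k\le d$, contains no $m_o$. For this $k$, let $Q=\{o:m_o>\theta_k\}$ and $\theta=\theta_{k+1}$. We have $\eta\le\theta$ and $1/K\le\theta$.

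Write $W(a,a')=a\cdot g(a')-p(a')$. On $B_K$ we have $W(a,a)\ge W(a,a')-O(\theta)$. Suppose that the entry indexed by $a'$ is within $1/K$ of the best for type $a$. The options outside $Q$ have probability $O(\theta)$, so $W(a,a')\ge W(a,a)-O(\theta)$.

Let $a''=a\pm he_o\in B_K$, where $h\in[\sqrt\theta,2\sqrt\theta]$. Add the last inequality to
\[W(a'',a'')\ge W(a'',a')-O(\theta)\qquad\mbox{and}\qquad W(a,a)\ge W(a,a'')-O(\theta).\]
The result is $(a''-a)\cdot(g(a')-g(a''))\le O(\theta)$. Using both signs and the bound on the derivatives of $g$, we get
\[|\hat g_o(a')-\hat g_o(a)|=O(\sqrt\theta/\eps)=O(\theta_k^3/\eps)\le\frac{\eps\theta_k}{2\Lambda}.\]
For $o\in Q$ we have $\hat g_o(a')\ge\theta_k/(2\Lambda)$. So the difference above is at most $\eps\hat g_o(a')$, and $y_o=(1-\eps)\hat g_o(a')$ satisfies~\eqref{eq:safe}. For $o\notin Q$ we have $y_o=0$ and $\hat g_o(a)\le2\theta\le2\eps$.
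\end{proof}

\begin{center}
\fbox{\begin{minipage}{5.7in}
{\sc Mechanism}: Draw $x$, $\xi$ and the copies of $z$. On bids $t$:
\begin{enumerate}
\item Offer each buyer $i$ the safe menu with the lexicographically first $Q$. If none is safe, offer only the entry $(0,0)$. Let $(y_i,P_i)$ be the best entry for type $t_i$, with ties broken in a fixed order.
\item Draw an outcome from $\hat X(\bar t)$. If it gives option $o$ to buyer $i$, let him keep it with probability $y_{io}/\hat g_{io}(\bar t_i)$.
\item A buyer who keeps option $o$ pays $P_i\,t_{io}/(t_i\cdot y_i)$, where $0/0=0$. All other buyers pay nothing.
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Proof of the Main Theorem}\label{sec:finish}
\begin{theorem}\label{thm:rule}
For every rule $x^0$ there is a feasible, DSIC, ex-post IR mechanism with non-negative payments that runs in time $(2n)^{{\rm poly}(1/\eps)}$ with oracle access to $x^0$. At every $t$, its expected welfare is at least $\E[t\cdot x^0(v)]-O(\eps n)$, where $v$ is drawn from~\eqref{eq:noise}.
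\end{theorem}
\begin{proof}
Suppose first that $n\ge K^{20}$. The utility of an entry for type $t_i$ exceeds its utility for type $\bar t_i$ by an amount in $[0,1/K]$. So the chosen entry is within $1/K$ of the best for $\bar t_i$. By~\eqref{eq:safe}, the probabilities in step 2 are at most $1$. The outcome is feasible by downward closure, and buyer $i$ has expected allocation exactly $y_i$.

Every menu has an entry of price $0$, so $0\le P_i\le t_i\cdot y_i$. Hence step 3 is ex-post IR and collects $P_i$ in expectation. Each buyer thus receives his favorite entry from a menu that does not depend on his bid. The mechanism is therefore DSIC for every draw of $x$, $\xi$ and the copies of $z$.

By Lemma~\ref{lem:global}, Markov's inequality and Lemma~\ref{lem:safe}, the expected number of buyers with no safe menu is $O(\eps n)$. Each of them loses at most $1$ relative to $\hat X(\bar t)$, and every other buyer loses at most $2d\eps$. Since $\E[t\cdot\hat X(\bar t)]=\E[t\cdot x(v)]$, the welfare bound follows from Theorem~\ref{thm:iron}.

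The mechanism evaluates $x$ at most $nN|B_K|$ times. The noise can be sampled with polynomially many bits to total variation distance $\eps$. This costs at most $\eps n$ in welfare and does not affect feasibility or incentives.

If $n<K^{20}$, draw $z$ and $\xi$, and run the VCG mechanism over the range
\[\big\{x^0(a+\lfloor Kz\rfloor+\xi):a\in\{0,\dots,K\}^{nd}\big\},\]
collecting payments as in step 3. This range is independent of the bids, contains $x^0(v)$, and has size $2^{{\rm poly}(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $x^0(v)=\A(t')$, where $t'$ is $v/K$ clipped to $[0,1]^{nd}$. By~\eqref{eq:close}, $\E\|t'-t\|_1=O(\eps n)$. The welfare of a fixed outcome and $\OPT(\cdot)$ are both $1$-Lipschitz in $\ell_1$. Hence $\E[t\cdot\A(t')]\ge\alpha\cdot\OPT(t)-O(\eps n)$, and Theorem~\ref{thm:rule} applies.
\end{proof}

\section{Bayesian Objectives and General Constraints}
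All mechanisms in this section run in time $(2n)^{{\rm poly}(1/\eps)}$, apart from the time to read an explicitly given prior.

\subsection{Algorithms with No Worst-Case Guarantee}
\begin{theorem}\label{thm:bayes}
Suppose the types are independent across buyers and we can sample from their distributions. For every algorithm $\A$ there is a DSIC, ex-post IR mechanism with expected welfare at least $\E[t\cdot\A(t)]-\eps n$.
\end{theorem}
\begin{proof}
Condition on $r$ and on the parameters $\sigma_1,\dots,\sigma_r$ of the jitters in $\xi$. The noise $v-K\bar t$ is then i.i.d.\ across buyers, with some law $\nu$. Round each $\sigma_k$ down to a multiple of $\eps/(nR)$. This changes the law of $v$ by at most $\eps$ in total variation, and so changes $\E[t\cdot x^0(v)]$ by at most $\eps n$ for any rule $x^0$. After rounding there are only $(2n)^{{\rm poly}(1/\eps)}$ possible laws $\nu$.

For each such $\nu$, let $\A_\nu(v)=\A(t')$, where each $t_i'$ is drawn from the posterior of $t_i$ given $v_i$ under noise law $\nu$. By~\eqref{eq:dens}, the likelihood of $v_i$ varies with $t_i$ by a factor of at most $\Lambda$. So rejection sampling, with $O(\Lambda\log(n/\eps))$ trials per buyer, fails with total probability at most $\eps$. Fix the coins of all these samplers in advance. Let $x^0(v)$ be the outcome $\A_\nu(v)$ with the largest inner product with $v$.

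When $\nu$ is the actual noise law, $(t',v)$ has the same distribution as $(t,v)$. Hence $\E[v\cdot x^0(v)]\ge\E[v\cdot\A(t)]$, ignoring sampling failures. Applying~\eqref{eq:close} to both sides, and charging $\eps n$ for failures, gives $\E[t\cdot x^0(v)]\ge\E[t\cdot\A(t)]-O(\eps n)$. Now apply Theorem~\ref{thm:rule}.
\end{proof}

\subsection{Revenue}
\begin{theorem}\label{thm:revenue}
Let $d=1$, and let the values be independent with explicitly given, finitely supported distributions on $[0,1]$. If $\A$ is an $\alpha$-approximation, there is a DSIC, ex-post IR auction with expected revenue at least $\alpha$ times the optimal BIC revenue, minus $\eps n$.
\end{theorem}
\begin{proof}
We use Myerson's theory~\cite{Myerson} in its standard form for finite supports. There are non-decreasing ironed virtual values $\varphi_i(t_i)\le1$ such that the optimal revenue of a BIC, interim IR auction is $\E\,\OPT(\varphi^+)$. Furthermore, a monotone allocation rule that depends on the values only through $\varphi$ has DSIC payments whose expected sum is its expected ironed virtual welfare.

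Run the allocation rule of Theorem~\ref{thm:main} on $\varphi^+$, and exclude the buyers with $\varphi_i<0$. This rule is monotone, and its ironed virtual welfare is at least $\alpha\cdot\OPT(\varphi^+)-\eps n$. The payments can be computed from the menus, and are collected only when the buyer is served.
\end{proof}

\subsection{Constraints That Are Not Downward Closed}
\begin{theorem}\label{thm:general}
Let $\F$ be arbitrary and let $\A$ be an $\alpha$-approximation. There is a feasible mechanism such that, at every $t$, the expected welfare is at least $\alpha\cdot\OPT(t)-\eps n$, and the buyers' largest expected gains from unilateral misreports sum to at most $\eps n$.
\end{theorem}
\begin{proof}
Downward closure was used only in step 2 of the mechanism. Instead, output a draw from $\hat X(\bar t)$ and charge buyer $i$ his price $p(\bar t_i)$. He gains at most $\df_{B_K}(\hat g_i)+1/K$ by lying. By Lemma~\ref{lem:global} and the sampling bound, these quantities sum to $O(\eps n)$ in expectation. The case $n<K^{20}$ is unchanged.
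\end{proof}

\appendix
\section{Maximal-in-Distributional-Range Reductions}\label{sec:midr}
A randomized allocation rule $\mathcal M$ is MIDR if $\E[t\cdot\mathcal M(t')]\le\E[t\cdot\mathcal M(t)]$ for all $t,t'$. A reduction that does not know $\F$ can only return an outcome of $\A$, possibly with some buyers excluded. The following is the construction of~\cite{GLT19}, with constant densities.

\begin{proposition}
Let $d=1$. Suppose a reduction makes $2^{o(n)}$ queries and is MIDR for every $\A$. Then for some exact algorithm and some input $t$, its expected welfare is at most $\OPT(t)-n/200+o(n)$.
\end{proposition}
\begin{proof}
Let $n$ be a multiple of $1000$, and identify sets with their indicator vectors. Let $\A_0$ serve the $n/100$ highest bidders. It is exact for the corresponding cardinality constraint. Draw sets $V,W$ of size $n/100$ uniformly, subject to $|V\cap W|=n/1000$. Let $\A_1(t)$ return $Y=\A_0(t)$, unless $|Y\cap W|>n/2000$ and $|Y\cap V|<n/500$, in which case it returns $\emptyset$.

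Consider input $V$. Given $V$, a fixed $Y$ of size $n/100$ with $|Y\cap V|<n/500$ has $\E|Y\cap W|\le3n/10^4$. By hypergeometric tail bounds, the runs with $\A_1$ and with $\A_0$ coincide with probability $1-o(1)$. The output $O$ of the run with $\A_0$ is independent of $W$ given $V$. So $\E|O\cap W|\ge\E|O\cap V|/10$.

Now consider input $W$. Given $W$, a fixed $Y$ of size $n/100$ has $\E|Y\cap V|\le11n/10^4$. So, with probability $1-o(1)$, the run with $\A_1$ coincides with a run in which every $Y$ with $|Y\cap W|>n/2000$ is replaced by $\emptyset$. Its expected welfare is therefore at most $n/2000+o(n)$.

The MIDR property for $\A_1$ gives $\E|O\cap V|\le n/200+o(n)$, whereas $\OPT(V)=n/100$.
\end{proof}

\end{document}
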